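\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quasisymmetric homogeneity]{Transitive families of quasisymmetric maps and quasisymmetric parameterizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Ahlfors $n$-regular metric space of topological dimension $n\neq4$ is locally quasisymmetric to $\R^n$ if and only if it is locally quasisymmetrically homogeneous. No uniformity or connectivity is assumed. In particular, an Ahlfors $n$-regular $n$-sphere whose quasisymmetric self-maps act transitively is quasisymmetric to the round sphere. This answers Question 5 of Heinonen and Semmes in every dimension other than four.
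\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Which metric spaces have good Euclidean coordinates? Bonk and Kleiner proved that an Ahlfors $2$-regular, linearly locally contractible $2$-sphere is quasisymmetric to the round sphere \cite{BK1}. Semmes showed that the corresponding statement fails in dimension three \cite{Semmes}, and there are counterexamples in higher dimensions as well \cite{HW,PV}. These examples have exceptional points, so it is natural to ask whether homogeneity restores the theorem. Heinonen and Semmes posed this problem in 1997 \cite[Question 5]{HS}.

Parameterizations are known to exist when the homogeneity comes from a group of maps with uniformly bounded distortion. Results of this kind were proved by Bonk and Kleiner \cite{BK2} and by Freeman \cite{Freeman}, who asked what remains true without such a group. Here we show that, outside dimension four, transitivity alone yields quasisymmetric coordinates.

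Section \ref{S:main} states the results and Section \ref{S:prelims} fixes terminology. In Section \ref{S:charts} we obtain approximate charts from homogeneity. Section \ref{S:small} shows how to remove distortion from a set of small measure, and Section \ref{S:smooth} how to smooth an approximate chart. These tools are combined in Section \ref{S:improve}. The proofs are completed in Section \ref{S:remains}.

\section{Main Results}\label{S:main}

A space is \emph{locally quasisymmetrically homogeneous} if, for any points $x$ and $y$, there is a quasisymmetric homeomorphism from a neighborhood of $x$ onto a neighborhood of $y$ that sends $x$ to $y$. The neighborhoods and the distortion may depend on the points. Throughout, $n\geq2$.

\begin{theorem}\label{T:local}
Let $n\neq4$, and let $X$ be a proper, Ahlfors $n$-regular metric space of topological dimension $n$. The following are equivalent.
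\begin{itemize}
\item[$(a)$] $X$ is locally quasisymmetrically homogeneous.
\item[$(b)$] Every point of $X$ has an open neighborhood that is quasisymmetrically homeomorphic to a ball in $\R^n$.
\end{itemize}
\end{theorem}

That $X$ is a topological manifold is part of the conclusion. For compact spaces there is a global version.

\begin{theorem}\label{T:global}
Let $n\neq4$, and let $X$ be an Ahlfors $n$-regular metric space homeomorphic to a closed connected Riemannian $n$-manifold $M$. The following are equivalent.
\begin{itemize}
\item[$(a)$] The quasisymmetric self-homeomorphisms of $X$ act transitively on $X$.
\item[$(b)$] They act transitively on ordered triples of distinct points.
\item[$(c)$] $X$ is quasisymmetrically homeomorphic to $M$.
\end{itemize}
\end{theorem}

Question 5 of \cite{HS} asks whether $(b)$ implies $(c)$ when $M=\Sp^n$ and $X$ is also linearly locally contractible. The case $n=2$ follows from \cite{BK1}, and the survey \cite{DPT} lists every case $n\geq3$ as open. The closest earlier result is \cite{BK2}, which assumes a uniformly quasi-M\"obius group action that is cocompact on triples; see also \cite{Kinneberg,FL}. Under that hypothesis a small ball can be enlarged to cover almost the whole space with bounded distortion, so one Euclidean tangent suffices. In Theorem \ref{T:global} no such enlargements are given.

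In \cite{Freeman}, the parameterization problem for homogeneous planes is reduced, by two-dimensional uniformization, to a problem about strong $A_\infty$ weights. We obtain a reduction of the same kind in higher dimensions.

\begin{corollary}\label{C:BL}
Let $n\neq4$, and let $X$ be a proper, Ahlfors $n$-regular, bi-Lipschitz homogeneous space of topological dimension $n$. Then $X$ is locally quasisymmetric to $\R^n$. If $X$ is homeomorphic to $\Sp^n$, then $X$ is bi-Lipschitz equivalent to the deformation of $\Sp^n$ by a strong $A_\infty$ weight.
\end{corollary}

We do not address whether the coordinates can be chosen bi-Lipschitz. The two dimensions in Theorem \ref{T:local} must agree, as the Heisenberg group and Ahlfors regular Cantor sets show.

Here is the idea of the proof. Near a suitable point, $X$ is bi-Lipschitz to a subset of $\R^n$ outside a set of very small density. By homogeneity, every small ball then has a chart with controlled distortion, valid outside a set of very small measure. On the exceptional sets we must change charts, infinitely many times, and each change costs a definite amount of distortion. Theorem \ref{T:small} prevents these costs from accumulating. It says that the distortion of a smooth map can be lowered to a dimensional constant on \emph{any} set of sufficiently small measure, with almost no increase elsewhere.

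The proof of Theorem \ref{T:small} draws on three known ideas: the compactness argument of Allard \cite{Allard} and De Philippis--Rindler \cite{DR}, Kuiper's corrugations \cite{Kuiper}, and Iwaniec's observation that a rank-one oscillation can lower the linear dilatation \cite{Iwaniec}. The smoothing in Section \ref{S:smooth} follows the finiteness method of Sullivan and Tukia--V\"ais\"al\"a \cite{Sullivan,TV82}; compare \cite{Kiikka} in dimension three.

Theorem \ref{T:global} is false for $n=4$, because there are homeomorphic smooth $4$-manifolds that are not quasiconformally equivalent \cite{DonSul}. A positive answer for $M=\Sp^4$ would imply that every smooth homotopy $4$-sphere is quasiconformally standard. In the proof of Theorem \ref{T:local}, only Section \ref{S:smooth} needs $n\neq4$.

\begin{question}
Does Theorem \ref{T:local} hold for $n=4$?
\end{question}

\section{Preliminaries}\label{S:prelims}

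Balls $B(x,t)$ are open, $|E|$ is Lebesgue measure, and $a_+=\max\{a,0\}$. A space is \emph{Ahlfors $n$-regular} if $\mathcal H^n(B(x,t))$ is comparable to $t^n$ for $0<t<\diam X$. A \emph{distortion function} is a homeomorphism $\eta$ of $[0,\infty)$.

Let $\sigma\geq0$. A map $F$, not necessarily continuous, is \emph{$\eta$-quasisymmetric on $D$ above $\sigma$} if, for all $x,y,z\in D$ with $d(x,z)>\sigma$, we have $F(x)\neq F(z)$ and
\[
d(F(x),F(y))\leq\eta\left(\frac{\max\{d(x,y),\sigma\}}{d(x,z)}\right)d(F(x),F(z)).
\]
For $\sigma=0$ this is ordinary quasisymmetry. The condition weakens as $\sigma$ increases. A map is \emph{weakly quasisymmetric} if $d(x,y)\leq d(x,z)$ implies $d(F(x),F(y))\leq H\,d(F(x),F(z))$ for a constant $H$.

\begin{fact}[{\cite[Theorems 10.19, 11.3, 11.14]{Heinonen}}]\label{F:QS}
A weakly quasisymmetric embedding of a connected doubling space into $\R^n$ is quasisymmetric. A quasisymmetric embedding of a uniformly perfect space has distortion function $m\max\{u^m,u^{1/m}\}$ for some integer $m$. A $K$-quasiconformal embedding of $B(p,2t)\subset\R^n$ is $\eta$-quasisymmetric on $B(p,t)$, where $\eta$ depends only on $K$ and $n$.
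\end{fact}

In the next lemma it is important that the new distortion function does not depend on $C$.

\begin{lemma}\label{L:perturb}
Given $\eta$ and $C\geq1$, there is $\Lambda$ with the following property. Suppose that $D=B(x,t)$ is connected, that $G$ is an $\R^n$-valued map which is $\eta$-quasisymmetric on $B(x,2t)$ above $\sigma$, and that
\[
|F(y)-G(y)|\leq C\diam G(B(y,\sigma))\qquad(y\in D).
\]
Then $F$ is $\eta'$-quasisymmetric on $D$ above $\Lambda\sigma$, where $\eta'(u)=4\eta(2u)$.
\end{lemma}

\begin{proof}
Take $x_1,x_2,x_3\in D$ with $d(x_1,x_3)>\Lambda\sigma$. Put $\Delta=|G(x_1)-G(x_3)|$ and $u=\max\{d(x_1,x_2),\Lambda\sigma\}/d(x_1,x_3)$. For large $\Lambda$, the errors $|F-G|$ at $x_1$ and $x_3$ are at most $\Delta/4$. For $i=1,2$, connectedness gives $z\in D$ with $d(x_i,z)=\Lambda\sigma/2$. The error at $x_i$ is then at most $\frac14|G(x_i)-G(z)|\leq\frac12\eta(2u)\Delta$. Hence $|F(x_1)-F(x_2)|\leq2\eta(2u)\Delta$ and $|F(x_1)-F(x_3)|\geq\Delta/2$.
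\end{proof}

\section{Approximate Charts}\label{S:charts}

In this section and in Section \ref{S:improve}, $X$ satisfies the hypotheses and condition $(a)$ of Theorem \ref{T:local}.

\begin{fact}[{\cite[Theorem 1.1]{Bate}}]\label{F:Bate}
Let $S$ be a purely $n$-unrectifiable subset of a complete metric space, with finite $\mathcal H^n$ measure and positive lower density almost everywhere. Then every bounded Lipschitz map into $\R^n$ is a uniform limit of maps that send $S$ to a null set.
\end{fact}

If $A\subset X$ is compact and $\psi$ is defined on $A$, we write $\delta=\dist(\cdot,A)$. We extend $\psi$ to $X$ by giving it its value at a nearest point of $A$.

\begin{lemma}\label{L:chart}
There are a nonempty open set $U\subset X$, a distortion function $\vartheta$ and a constant $C_0$ with the following property. Given $\eps>0$ and $T\geq1$, for all sufficiently small $t>0$ and all $a\in U$ there are a compact set $A$ and a $\vartheta$-quasisymmetric embedding $\psi:A\to\R^n$ such that:
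\begin{enumerate}
\item $\delta\leq\eps t$ on $B(a,Tt)$, and each point of $B(0,T)$ is within $\eps$ of $\psi(A)$;
\item $\psi(B(a,t))\subset B(0,1)$ and $\diam\psi(B(a,t))\geq1/C_0$;
\item the balls $B\big(\psi(y),4\diam\psi(B(y,T\delta(y)))\big)$, for $y\in B(a,Tt)\setminus A$, cover a set of measure at most $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity and the sum theorem for dimension, every ball in $X$ has dimension $n$. A compact ball therefore has a map to $\R^n$ with a stable value \cite[Theorem VI 2]{HuW}. We may take this map to be Lipschitz, and every uniformly close map has an image with interior. By Fact \ref{F:Bate}, $X$ is not purely unrectifiable. By \cite{Kirchheim} there is a bi-Lipschitz embedding $\psi_0:A_0\to\R^n$ of a compact set $A_0\subset X$ of positive measure. Fix a density point $x_0$ of $A_0$ whose image, which we take to be $0$, is a density point of $\psi_0(A_0)$.

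For positive integers $k,m$, consider the points $x$ for which there is an embedding $h:B(x,1/k)\to B(x_0,m)$ with distortion function $m\max\{u^m,u^{1/m}\}$, with $h(x)=x_0$, and with image containing $B(x_0,1/m)$. These countably many sets cover $X$. By Baire's theorem one of them is dense in an open set $U$.

Given $a$ and $t$, choose such an $x$ in $B(a,t/2)$, with its map $h$. Put $t'=\diam h(B(x,2t))$. This tends to zero with $t$, uniformly in $a$. Define
\[
A=h^{-1}\big(A_0\cap\overline B(x_0,1/(2m))\big),\qquad \psi=\frac{\psi_0\circ h}{Ct'},
\]
where $C$ is a fixed large constant. For each fixed $T'$, the density assumptions show that $A_0$ is $o(t')$-dense in $B(x_0,T't')$ and that $\psi_0(A_0)$ is $o(t')$-dense in $B(0,T't')$. Quasisymmetry of $h$ now gives (1) and (2).

For (3), write $\delta_0=\dist(\cdot,A_0)$. The set $h(B(y,3T\delta(y)))$ lies in the ball about $h(y)$ of radius $C(T)\delta_0(h(y))$. The balls $B(h(y),\delta_0(h(y)))$ lie in $B(x_0,T't')\setminus A_0$ for some $T'=T'(T)$. By Ahlfors regularity, a disjoint Vitali subfamily has radii $\delta_i$ with $\sum\delta_i^n=o(t'^n)$. The balls in (3) are covered by balls of radii $C(T)\delta_i/t'$, which proves (3).
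\end{proof}

We call $\psi$ a \emph{chart at $(a,t)$}. For $p\in B(0,T)$, choose $g(p)\in A$ with $|\psi(g(p))-p|\leq\eps$. After enlarging $\vartheta$, the map $g$ is $\vartheta$-quasisymmetric above $4\eps$, and $\psi$ is $\vartheta$-quasisymmetric on any set $D$ above $4\sup_D\delta$.

Applying $g$ to a line segment joins nearby points $x,y\in U$ by a chain of diameter at most $Cd(x,y)$ whose steps are at most $d(x,y)/2$. Iteration gives a curve of comparable diameter. Thus $d$ is locally bi-Lipschitz equivalent to the metric given by the infimal diameter of a continuum containing two points. We shrink $U$ and use this metric from now on. Lemma \ref{L:chart} remains valid, and \emph{all small balls in $U$ are connected}.

\section{Distortion on Sets of Small Measure}\label{S:small}

Let $A$ be an invertible matrix with singular values $e^{x_i}$, and let $\bar x$ be the mean of the $x_i$. Write $S(A)$ for the trace-free part of $\frac12\log(A^TA)$, and put
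\[
\Phi(A)=|S(A)|^2=\sum_i(x_i-\bar x)^2.
\]
A bound on $\Phi(Df)$ is equivalent to a bound on the dilatation of $f$. The quantity $\Phi(A(I+N))$ is a smooth function of $S(A)$ and $N$ for small $N$. Its derivative at $N=0$ is $2\langle S(A),N\rangle$.

A \emph{scale} is a bounded positive $1$-Lipschitz function $s$. A smooth immersion $f$ is \emph{tame at scale $s$}, with constants $\mathbf C=(C_k)$, if $|D^kf|\leq C_k|Df|s^{1-k}$ for all $k\geq2$. A set $E$ is \emph{$\eps$-thin at scale $s$} if $|E\cap B(x,s(x))|\leq\eps s(x)^n$ for all $x$.

\begin{theorem}\label{T:small}
There is $\Phi_*=\Phi_*(n)$ with the following property. Given $K$, $\mathbf C$ and $s_0\in(0,1]$, there is $\eps>0$ as follows. Let $f:B(0,10)\to\R^n$ be an immersion with $\Phi(Df)\leq K$ that is tame at the constant scale $s_0$ with constants $\mathbf C$. Let $E\subset B(0,9)$ be compact with $|E|\leq\eps$. Then there is a smooth embedding $h:B(0,9)\to B(0,10)$ with $|h-\id|\leq s_0$ such that
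\[
\Phi(D(f\circ h))\leq\Phi(Df)+6\ \text{ everywhere},\qquad \Phi(D(f\circ h))\leq\Phi_*\ \text{ on }E.
\]
\end{theorem}

We use one lemma where $S(Df)$ is invertible and another where it is singular.

\begin{lemma}\label{L:div}
There are $C_1,\eps_1>0$, depending only on $n$, such that if a compact set $E$ is $\eps_1$-thin at scale $s$, then some smooth vector field $u$ satisfies
\[
|u|\leq s,\qquad |Du|\leq C_1,\qquad \dv u\geq1\ \text{ on }E.
\]
\end{lemma}

\begin{proof}
Fix $c>0$. We claim that for some $k$, every compact $E\subset\overline B(0,1)$ with $|E|\leq1/k$ admits $u\in C_c^\infty$ with $|u|\leq c$, $|Du|\leq k$, and $\dv u\geq2$ on $E$.

Suppose that $E_k$ is a counterexample for each $k$. The Hahn--Banach theorem gives a probability measure $\nu_k$ on $E_k$ such that $|\int\dv u\,d\nu_k|\leq2$ for all $u$ obeying the two bounds. A second application gives measures $M_k,b_k$ with
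\[
\nabla\nu_k=\dv M_k+b_k,\qquad \|M_k\|\leq2/k,\qquad\|b_k\|\leq2/c.
\]
After mollifying, all three are smooth and $\nu_k$ is supported in a subset of $B(0,2)$ of measure at most $2/k$. Then
\[
\nu_k=\Delta^{-1}\dv\dv M_k+\Delta^{-1}\dv b_k.
\]
The first term tends to zero as a distribution. It also tends to zero in measure, by the Calder\'on--Zygmund weak type estimate. Since $\nu_k\to0$ in measure, so does the second term. But the second term is precompact in $L^1_{\rm loc}$, being the convolution of a bounded sequence in $L^1$ with a kernel homogeneous of degree $1-n$. It therefore tends to zero in $L^1_{\rm loc}$. Thus $\nu_k\to0$ as a distribution, a contradiction.

Now take a Whitney partition of unity $\{\zeta_i\}$ at scale $s$. Apply the rescaled claim to $E\cap\operatorname{supp}\zeta_i$, obtaining $u_i$, and set $u=\sum\zeta_iu_i$. The terms involving $\nabla\zeta_i$ are bounded by $C(n)c$. A small $c=c(n)$ completes the proof.
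\end{proof}

\begin{lemma}\label{L:rankone}
There is $m_*=m_*(n)$ such that if $\Phi(A)\geq m_*$ and $S(A)$ is singular, then there are $v,w\in\R^n$ with $S(A)w\neq0$ for which $t\mapsto\Phi(A(I+t\,v\otimes w))$ has zero first derivative and negative second derivative at $0$.
\end{lemma}

\begin{proof}
We may assume that $A$ is diagonal and $\bar x=0$. Three of its entries are $e^a,1,e^{-b}$, where $e^a$ is the largest and $e^{-b}$ the smallest. Both $a$ and $b$ tend to infinity with $\Phi(A)$, and $1/(n-1)\leq a/b\leq n-1$. We perturb only this $3\times3$ block. Put
\[
p_1=\frac b{a+b},\quad p_2=-1,\quad p_3=\frac a{a+b},\qquad
w=(1,\gamma,\gamma^2),\quad v=(p_1,p_2/\gamma,p_3/\gamma^2),
\]
where $\gamma=\gamma(n)>0$ is small. Since $v\cdot w=0$, the determinant does not change. The logarithmic singular values $x_i(t)$ of the block satisfy $x_i'(0)=p_i$. Hence the first derivative of $\Phi$ is $2(ap_1-bp_3)=0$.

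The operator norm is smooth near matrices of rank one. Apply this to the block and to its inverse. As $a,b\to\infty$ we obtain
\[
x_1(t)-a=\log|e_1+tv_1w|+o(1),\qquad -x_3(t)-b=\log|e_3-tw_3v|+o(1),
\]
with errors small in $C^2$ near $t=0$. The two logarithms have second derivatives $-p_1^2+O(\gamma^2)$ and $-p_3^2+O(\gamma^2)$ at $0$. Since $x_2(0)=0$, the second derivative of $\Phi$ is
\[
2\sum p_i^2-2a\big(p_1^2+O(\gamma^2)+o(1)\big)-2b\big(p_3^2+O(\gamma^2)+o(1)\big).
\]
As $p_1,p_3\geq1/n$, this is negative for small $\gamma$ and large $a,b$. Finally, the first coordinate of $S(A)w$ is $a\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:small}]
Fix an integer $m\geq m_*+3$. We describe a stage that improves the bound on $E$ from $m$ to $m-1$. Cover the compact set $\{m-2\leq|S|^2\leq m+1\}$ of trace-free symmetric matrices by finitely many open sets $O_\alpha\subset\{m-3<|S|^2<m+2\}$, each of one of the following kinds.
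\begin{itemize}
\item[(I)] There is an invertible $S_\alpha$ such that $2\langle S,S_\alpha^{-1}N\rangle\geq1$ whenever $S\in O_\alpha$, $|N|\leq2C_1$ and $\tr N\geq3/4$.
\item[(II)] There are a vector $w$ and smooth maps $v,z:O_\alpha\to\R^n$ such that, for $S=S(A)\in O_\alpha$,
\[
\Phi(A(I+t\,v\otimes w))=\Phi(A)-t^2+O(t^3),\qquad 2\langle S,z\otimes w\rangle=1.
\]
\end{itemize}
Invertible matrices have neighborhoods of the first kind. Singular ones have neighborhoods of the second kind, by Lemma \ref{L:rankone}. Choose $\chi_\alpha\in C_c^\infty(O_\alpha)$ with $\sum\chi_\alpha^2=1$ on the compact set. Let $\tau>0$ be small, depending only on $m$ and $n$.

\smallskip
\emph{One step.} Fix $\alpha$. Suppose that $f$ is tame at scale $s$ and that $E$ is $\eps$-thin at that scale. Write $\chi=\chi_\alpha(S(Df))$. We construct $h=\id+u$, with $|u|/s$ as small as desired and $|Du|=O(\tau)$, such that
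\begin{equation}\label{E:gain}
\Phi(D(f\circ h))\leq\Phi(Df)-\tau^2\chi^2+O(\tau^3)\quad\text{on }E.
\end{equation}
The implicit constants depend only on $m$ and $n$, and $u$ vanishes off the support of $\chi$. Moreover, $f\circ h$ will be tame at a new scale $s'\leq s$, at which $E$ is $\eps'$-thin. The new tameness constants do not depend on $\eps'$, and any $\eps'>0$ can be achieved if $\eps$ is small enough.

Below, $\omega$ is small in terms of $\tau$ and the tameness constants of $f$. We will have $|u|=O(\omega s)$. The errors caused by differentiating the slowly varying coefficients, and by replacing $Df\circ h$ with $Df$, are then at most $\tau^3$.

In case (II), choose smooth functions $\zeta_k$ with $\sum\zeta_k^2=1$, supported where $s$ is comparable to $2^{-k}$, and with derivatives bounded at scale $s$. Put
\[
p=\sqrt2\sum_k\zeta_k\cos(2^kw\cdot x/\omega).
\]
Both $p$ and $p^2-1$ are locally sums of boundedly many terms $b(x)\cos(\xi\,w\cdot x)$, where $b$ varies at scale $s$ and $\xi$ is comparable to $1/(\omega s)$. Replace each cosine by $\xi^{-1}\sin(\xi\,w\cdot x)$. This gives functions $P,Q=O(\omega s)$ with $\nabla P=pw+O(\omega)$ and $\nabla Q=(p^2-1)w+O(\omega)$. Set
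\[
u=\tau\chi Pv+\tau^2\chi^2Qz,
\]
where $v$ and $z$ are evaluated at $S(Df)$. The change in $\Phi$ is
\[
-\tau^2\chi^2p^2+\tau^2\chi^2(p^2-1)+O(\tau^3),
\]
which gives \eqref{E:gain}. We take $s'=\omega s$ and $\eps=\omega^n\eps'$.

In case (I), call a ball $B(y,t)$ \emph{heavy} if $t\leq s(y)$ and $|E\cap B(y,t)|\geq\eps't^n$. For a large $\Gamma=\Gamma(n)$ and a very small $\sigma>0$, put
\[
s'(x)=\sigma+\sup_{B(y,t)\text{ heavy}}\big(t-|x-y|/\Gamma\big)_+ .
\]
If $\eps/\eps'$ is small, then $s'\leq\omega s$. No ball $B(x,s'(x))$ is heavy, so $E$ is $\eps'$-thin at scale $s'$. The compact set $E'=\bigcup_{x\in E}\overline B(x,s'(x))$ is covered by the closed $2\sigma$-neighborhood of $E$ and the $(\Gamma+4)$-fold dilates of the heavy balls. By the Vitali covering lemma, $E'$ is $\eps_1$-thin at scale $\omega s$ when $\eps$ and $\sigma$ are small.

Let $u_0$ be the field given by Lemma \ref{L:div} for $E'$ and $\omega s$. Mollify $u_0$ at a smooth variable radius that lies between $s'/4$ and $s'/2$ and has gradient $O(1/\Gamma)$. The result $u_1$ satisfies
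\[
|u_1|=O(\omega s),\quad |Du_1|\leq2C_1,\quad |D^ku_1|=O_k(s'^{1-k}),\quad \dv u_1\geq3/4\ \text{ on }E.
\]
Then $u=-\tau^2\chi^2S_\alpha^{-1}u_1$ has the required properties.

\smallskip
\emph{Iteration.} A cycle consists of one step for each $\alpha$. During a cycle, $S(Df(x))$ moves by $O(\tau)$. At a point of $E$ where $m-\frac32\leq\Phi\leq m$, a cycle therefore lowers $\Phi$ by at least $\tau^2/4$. At any point of $E$ it raises $\Phi$ by at most $O(\tau^3)$. After $\lceil8/\tau^2\rceil$ cycles the bound on $E$ has improved from $m$ to $m-1$.

Perform these stages for $m=\lceil K\rceil,\lceil K\rceil-1,\dots$ down to $\lceil m_*\rceil+3$. The number of steps is fixed in advance. We can therefore choose the tameness constants in forward order and then the thinness thresholds in reverse order. Each $h$ is injective because $|Du|<1/2$. We arrange that the total displacement is less than $s_0$, shrinking the domain slightly at each step.

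Stage $m$ alters the derivative at a point only while $m-3<\Phi<m+2$ there, and each step changes $\Phi$ by at most $1$. If $m$ is the first stage that affects $x$, the original value at $x$ exceeded $m-3$ and the final value is at most $m+3$. This proves the remaining inequality.
\end{proof}

\section{Smoothing with Local Bounds}\label{S:smooth}

We need two results from topology.

\begin{fact}[{\cite{EK}}]\label{F:EK}
Let $C$ be a compact subset of an open set $V\subset\R^n$. Every embedding $V\to\R^n$ sufficiently close to the inclusion agrees on $C$ with a homeomorphism of $\R^n$ supported in $V$. This homeomorphism can be taken to approach the identity as the embedding approaches the inclusion.
\end{fact}

The second is the obstruction theory for straightening handles. For $n\geq5$ see \cite[Essays I, IV and V]{KS}. For $n\leq3$ there are no obstructions \cite{Moise}.

\begin{fact}\label{F:KS}
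Let $n\neq4$. Let $u$ be a topological immersion into $\R^n$ of a neighborhood of a finite linear complex in $\R^n$. Suppose that $u$ is a smooth immersion near the $(k-1)$-skeleton. It determines a simplicial $k$-cocycle with values in a finite group, which is $\pi_k(\mathrm{TOP}/\mathrm O)$ for $n\geq5$ and zero for $n\leq3$.

If the cocycle vanishes on a $k$-simplex, then precomposition with a homeomorphism supported near the interior of that simplex makes $u$ a smooth immersion near it. Precomposition with a homeomorphism supported near the interior of a $(k-1)$-simplex can preserve smoothness near the $(k-1)$-skeleton while changing the cocycle by the coboundary of any cochain supported on that simplex.
\end{fact}

\begin{lemma}\label{L:smooth}
Let $n\neq4$. One can assign a constant $K(\eta)$ to each distortion function so that the following holds for any $\eta^*\leq\eta$ and all sufficiently large $\Lambda$. Let $s\leq1/\Lambda$ be a $(10\Lambda)^{-1}$-Lipschitz scale, and let $\varphi:[-20,20]^n\to\R^n$. Suppose that for each $p\in[-18,18]^n$,
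\begin{equation}\label{E:window}
\varphi\text{ is $\eta$-quasisymmetric on }B(p,\Lambda s(p))\text{ above }s(p)/\Lambda.
\end{equation}
Then there is a smooth immersion $f:B(0,10)\to\R^n$ such that:
\begin{enumerate}
\item $|f(p)-\varphi(p)|\leq2\diam\varphi(B(p,s(p)))$;
\item $f$ is injective on each $B(p,\Lambda s(p)/8)\cap B(0,10)$;
\item $\Phi(Df)\leq K(\eta)$, and $f$ is tame at scale $s$ with constants depending only on $\eta,\eta^*,n$;
\item $\Phi(Df(p))\leq K(\eta^*)$ wherever \eqref{E:window} holds with $\eta^*$ in place of $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $[-16,16]^n$ into dyadic cubes whose sizes are comparable to a small dimensional multiple of $s$. Triangulate them with finitely many local configurations. Say that a map has \emph{finite type} if its restrictions to fixed enlargements of the cubes belong to a finite list, up to dyadic dilations and translations of the domain and range. The lists below do not depend on $\varphi$ or $s$.

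By Arzel\`a--Ascoli, when $\Lambda$ is large the restriction of $\varphi$ to $4Q$ is as close as we please, relative to $\diam\varphi(Q)$, to an $\eta$-quasisymmetric embedding. Choose such an approximation $\varphi_Q$ from a fixed fine net of normalized embeddings. Round the normalizing dilation to a power of two, and the translation to a correspondingly fine dyadic lattice. Then only finitely many configurations of neighboring maps $\varphi_Q$ occur.

Color the cubes with a bounded number of colors so that cubes of one color have disjoint enlargements. We glue the $\varphi_Q$ one color at a time. If $\varphi_1$ is the map constructed so far, then $\varphi_Q^{-1}\circ\varphi_1$ is close to the inclusion on the overlap. Shrink the overlap slightly and extend this map by Fact \ref{F:EK}. Precomposing $\varphi_Q$ with the extension makes it agree with $\varphi_1$. We make one choice for each local configuration.

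The result is an immersion $\varphi_1$ of finite type, as close to $\varphi$ as we please if the net is fine enough. It is injective on $B(p,\Lambda s(p)/4)$. Indeed, very close points lie in one enlarged cube, where $\varphi_1$ is an embedding. Other pairs are separated by \eqref{E:window} and the closeness to $\varphi$.

We now smooth $\varphi_1$ by induction over the skeleta. The cube is contractible, so at each stage the cocycle in Fact \ref{F:KS} is the coboundary of some cochain. Cancel it by modifications near the $(k-1)$-simplices, and then smooth near the $k$-simplices. The cochain is chosen globally, but its values lie in a finite group. Each local modification can thus be chosen once for each local configuration and each value of the cochain. Finite type is preserved.

After $n+1$ stages we have a smooth immersion $f=\varphi_1\circ h$ of finite type, where $h$ moves each point across a bounded number of cubes. This proves (1)--(3).

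For (4), let $N_0$ bound the number of cubes across which any of these local choices has an influence. It depends only on $n$. Call a cube with center $p$ \emph{special} if $\varphi$ is $\eta^*$-quasisymmetric on $B(p,\Lambda s(p)/2)$ above $2s(p)/\Lambda$. At cubes whose $2N_0$-neighborhood consists of special cubes, use the net and the choices made for $\eta^*$. Elsewhere use those for $\eta$, taken at least as fine. The coarser approximations influence only special cubes, where they suffice for both gluing and injectivity. At a point as in (4), $f$ therefore belongs to the finite list constructed for $\eta^*$ alone.
\end{proof}

\section{Improving an Approximate Parameterization}\label{S:improve}

We work in the set $U$ of Section \ref{S:charts}. The next construction is local. It shrinks the domain by a bounded multiple of $\sup R$, and we suppress this from the notation.

\begin{proposition}\label{P:step}
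There are distortion functions $\eta^*\geq\vartheta$ and $\eta$, and a constant $C$, such that for every sufficiently large $W$ there is $t_0>0$ with the following property. Call $(F,R)$ a \emph{state} if $R$ is $\frac1{100}$-Lipschitz, $0\leq R\leq t_0$, and $F$ is an $\R^n$-valued map that is $\eta^*$-quasisymmetric on $B(x,R(x))$ above $R(x)/W$ whenever $R(x)>0$. For each state there is a state $(F',R')$ such that:
\begin{enumerate}
\item $R'\leq R/W$;
\item $|F'(x)-F(x)|\leq\diam F(B(x,CR(x)/W))$, and $F'=F$ where $R=0$;
\item $F'$ is $\eta$-quasisymmetric on $B(x,t)$ above $Ct/W$ whenever $t>0$ and $R'(x)/2\leq t\leq R(x)/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\beta>0$. Cover $\{R>0\}$ by a Whitney family of balls $B(a,\beta R(a))$, and choose a chart $\psi=\psi_a$ at each $(a,\beta R(a))$. We regard $\psi_a$ as defined on $B(a,R(a)/4)$. If $\beta$ is small in terms of $\vartheta$ and $C_0$, then $g([-20,20]^n)$ and $\{|\psi|<10\}$ lie in $B(a,R(a)/8)$.

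Color the centers with $N$ colors so that the balls $B(a,R(a)/4)$ of one color are disjoint. Choose $c>0$ so that $|\psi|<3$ on $B(x,2t)$ whenever $t\leq cR(x)$ and $B(x,t)$ meets $\{|\psi|<2\}$. The numbers $\beta,N,c$ depend only on $X$. Let $U_j$ be the union of the sets $\{|\psi_a|<1\}$ belonging to the first $j$ colors. Thus $U_0=\emptyset$ and $U_N=\{R>0\}$.

We construct maps $F_j$ and functions $r_j\geq0$ with the following properties. The function $r_j$ records the scale below which $F_j$ is not yet controlled.
\begin{itemize}
\item[$(a_j)$] $r_j$ is $M_j^{-1}$-Lipschitz, $r_j\leq\lambda_jR$, and $r_j\geq w_jR$ outside $U_j$. Also, $|F_j(x)-F(x)|\leq\diam F(B(x,\lambda_jR(x)))$.
\item[$(b_j)$] $F_j$ is $\eta_j$-quasisymmetric on $D$ above $\sup_Dr_j$, for every ball $D=B(x,t)$ with $t\leq cR(x)$.
\item[$(c_j)$] If $x\in U_j$, then $W_jr_j(x)\leq R(x)/W^2$, and $F_j$ is $\eta_j^*$-quasisymmetric on $D$ above $\sup_Dr_j$ for every ball $D\subset B(x,W_jr_j(x))$.
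\end{itemize}
We start with $F_0=F$, $\eta_0=\eta^*$, $w_0=\lambda_0=2/W$ and $r_0=\lambda_0R$.

The order of the choices is essential. The function $\eta^*_{j+1}\geq\eta_j^*$ will depend only on $\eta_j^*$ and $X$. We can therefore determine all these functions first, starting from $\eta_0^*=\vartheta$, and \emph{define} $\eta^*=\eta_N^*$. The remaining choices are made in this order:
\[
\eta_j,\Lambda_j;\quad M_N,\dots,M_0;\quad W;\quad W_N=400W,\dots,W_0;\quad w_1,\dots,w_N;\quad \eps,T;\quad t_0.
\]
Here $\Lambda_j$ is defined below, and $\eps,T$ are the chart parameters. Each $\lambda_j$ is a fixed multiple of $1/W$, and $w_{j+1}$ is much smaller than $w_j$.

Suppose that $F_j,r_j$ have been constructed, and fix a center $a$ of color $j+1$.

\smallskip
\emph{Step 1: smoothing.} Put $\bar r=\max\{r_j,w_jR\}$ and $\varphi=F_j\circ g$. We apply Lemma \ref{L:smooth} with the distortion functions obtained by composing $\eta_j$ and $\eta_j^*$ with that of $g$. Take its parameter $\Lambda$ sufficiently large. For a still larger constant $\Lambda''$, define
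\[
\rho(q)=\diam\psi\big(B(g(q),\bar r(g(q)))\big),\qquad
s(p)=\sup_q\Big(\Lambda''\rho(q)-\frac{|p-q|}{10\Lambda}\Big).
\]
If $q$ nearly attains this supremum, then $B(p,\Lambda s(p))$ lies within a bounded multiple of $\rho(q)$ of $q$. Its image under $g$ lies within a bounded multiple of $\bar r(g(q))$ of $g(q)$. For large $M_j$, the function $\bar r$ varies by at most a factor of two there. Thus, for a constant $\Lambda'$ depending only on $\eta_j,\eta_j^*$ and $X$,
\begin{equation}\label{E:transfer}
g(B(p,\Lambda s(p)))\subset B\big(g(p),\Lambda'\bar r(g(p))\big).
\end{equation}
Since $s\geq\Lambda''\rho$, pairs in $B(p,\Lambda s(p))$ at distance greater than $s(p)/\Lambda$ are sent by $g$ to pairs at distance greater than $2\bar r(g(p))$. Hence $(b_j)$ implies \eqref{E:window}. We have $s\leq1/\Lambda$ for large $W$, and $s\geq s_0$ for a positive constant $s_0$ depending on $w_j$. Let $f$ be the resulting smooth immersion.

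The map $f$ is injective. Lemma \ref{L:smooth}(2) handles pairs with $|p-q|<\Lambda s(p)/8$. For other pairs it suffices to see that the errors in Lemma \ref{L:smooth}(1) are less than $|\varphi(p)-\varphi(q)|/2$. If $2d(g(p),g(q))\leq cR(g(p))$, this follows from $(b_j)$ because $\Lambda$ and $M_j$ are large. For more distant pairs, $(a_j)$ and Lemma \ref{L:perturb} show that
\begin{equation}\label{E:large}
F_j\text{ is $4\eta^*(2\,\cdot)$-quasisymmetric on }B(x,R(x)/2)\text{ above }O(R(x)/W).
\end{equation}
With $x=a$, this gives the same conclusion for large $W$.

\smallskip
\emph{Step 2: lowering the distortion.} Let $E\subset B(0,9)$ be the union of a shell $\{\,||p|-1|<\kappa\}$ and the part in $B(0,9)$ of the balls in Lemma \ref{L:chart}(3). Choose $\kappa$ and $\eps$ so small that $|E|$ is below the threshold of Theorem \ref{T:small} for $f$ and $s_0$. Apply that theorem to a compact exhaustion of the open set $E$. The resulting embeddings have uniformly bounded dilatation and stay close to $f$. A subsequence converges locally uniformly to an embedding $\hat f$.

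By Fact \ref{F:QS}, $\hat f$ is quasisymmetric on $B(0,4)$, with a distortion function depending only on $\eta_j$ and $X$. On a ball $B\subset B(0,4)$ we have a distortion function depending only on $\eta_j^*$ and $X$ in either of the following situations:
\begin{itemize}
\item[(i)] $2B\subset E$;
\item[(ii)] for every $p\in2B$, the ball on the right of \eqref{E:transfer} is one of the balls covered by $(c_j)$.
\end{itemize}
In (ii) we use Lemma \ref{L:smooth}(4) and the first inequality of Theorem \ref{T:small}.

Put $G=\hat f\circ\psi$. If $|\psi(y)|<3$ and $p=\psi(y)$, then $F_j(y)$, $\varphi(p)$, $f(p)$ and $\hat f(p)$ differ by at most a constant times $\diam\varphi(B(p,3s(p)))$. Points at distance $\Lambda s(p)/4$ from $p$ have much more distant images under both $\varphi$ and $\hat f$. After increasing $\Lambda'$, \eqref{E:transfer} therefore gives
\begin{equation}\label{E:error}
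|F_j(y)-G(y)|\leq C'\min\big\{\diam G(B_y),\ \diam F_j(B_y)\big\},\qquad B_y=B(y,\Lambda'\bar r(y)).
\end{equation}
Here $C'$ depends only on $\eta_j,\eta_j^*$ and $X$. Choose $\Lambda_j$ larger than $4\Lambda'$ times the constant in Lemma \ref{L:perturb} for $C'$ and the distortion functions of $G$.

\smallskip
\emph{Step 3: the new map.} Let $P_a=\{|\psi_a|<2\}\setminus U_j$, and let $P$ be the union of these sets over the current color. Define $F_{j+1}=G$ on each $P_a$, and $F_{j+1}=F_j$ elsewhere. With $M=2M_{j+1}$, set $r_{j+1}=\max\{r^1,r^2,r^3\}$, where
\begin{align*}
r^1(x)&=\big(\Lambda_jr_j(x)-\dist(x,X\setminus P)/M\big)_+,\\
r^2(x)&=\sup_{y\in P}\big(4\delta(y)-d(x,y)/M\big)_+,\\
r^3(x)&=\big(w_{j+1}R(x)-\dist(x,X\setminus U_{j+1})/M\big)_+.
\end{align*}
In $r^2$, the function $\delta$ is that of the chart to which $y$ belongs.

We have $r_j\geq w_jR$ outside $U_j$, and in particular on $P$. If $w_{j+1}$ and $\eps$ are small, it follows that $r_{j+1}=r^1=\Lambda_jr_j$ outside $P$. Condition $(a_{j+1})$ follows from \eqref{E:error} and \eqref{E:large}, provided that $M_j\geq2\Lambda_jM_{j+1}$ and $\lambda_{j+1}/\lambda_j$ is large.

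\smallskip
\emph{Step 4: verification of $(b_{j+1})$.} If $D$ misses $P$, use $(b_j)$. If $D\subset P_a$, then $F_{j+1}=G$ is quasisymmetric on $D$ above $4\sup_D\delta\leq\sup_Dr^2$.

In the remaining case the connected ball $D$ meets the boundary of $P_a$, where $r_{j+1}\geq\Lambda_jw_jR$. Hence
\[
\sup_Dr_{j+1}\geq\tfrac12\Lambda_j\sup_{D\setminus P}\bar r.
\]
The map $G$ is quasisymmetric on $2D$ above $O(\eps R)$. It agrees with $F_{j+1}$ on $D\cap P$ and satisfies \eqref{E:error} on $D\setminus P$. Lemma \ref{L:perturb} now gives $(b_{j+1})$.

In the last two cases, the distortion function obtained on $D$ depends only on $\vartheta$ and on the distortion function of $\hat f$ on $\psi(2D)$. When $D\subset P_a$, only $\psi(D)$ is involved.

\smallskip
\emph{Step 5: verification of $(c_{j+1})$.} Let $x\in U_{j+1}$ with $r_{j+1}(x)>0$. Put $\varrho=W_{j+1}r_{j+1}(x)$, and let $D\subset B(x,\varrho)$.

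Suppose first that $r_{j+1}(x)=r^1(x)$. There is $x'\in U_j$ with $d(x,x')\leq M\Lambda_jr_j(x)$. This is clear if $x\in U_j$. Otherwise $|\psi_a(x)|<1$ for some $a$, and positivity of $r^1(x)$ gives a point $x'\notin P$ within that distance. For large $W$ we have $|\psi_a(x')|<2$, so $x'\in U_j$. For large $M_j$ we also have $r_j(x')\geq r_j(x)/2$.

If $W_j/W_{j+1}$ is large, then $B(x,\varrho)$ lies well inside $B(x',W_jr_j(x'))$, and $\varrho\leq R(x)/W^2$. If $D$ misses $P$, we may use $(c_j)$ directly. If $D$ meets $P$, the Lipschitz bound on $r_j$ gives $w_jR=O(r_j(x')+\varrho)$ near $D$. Take a Euclidean ball $B\supset\psi(2D)$ of comparable diameter. For $p\in2B$, the balls in \eqref{E:transfer} then lie within $O(W_{j+1}r_j(x'))$ of $x'$, with a constant independent of the $W_i$. Thus (ii) holds if $W_j/W_{j+1}$ is large. Step 4 gives a distortion function depending only on $\eta_j^*$ and $X$.

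Now suppose that $r_{j+1}(x)>r^1(x)$. Then $x\in P_a$ and $|\psi_a(x)|<1$ for some $a$. By taking $w_{j+1}$ and $\eps$ small, we ensure that $\varrho\leq R(x)/W^2$ and that $\varrho$ is much smaller than $w_jR(x)$. The ball $B(x,\varrho)$ lies in $P_a$, since otherwise $r^1(x)$ would be at least $w_jR(x)/2$. There are two possibilities.

If $r_{j+1}(x)=r^2(x)$, then $B(x,\varrho)\subset B(y,T\delta(y))$ for some $y\in P_a\setminus A$, provided that $T$ is large. If $r_{j+1}(x)=r^3(x)$, then $x$ is within $Mw_{j+1}R(x)$ of a point where $|\psi_a|\geq1$. For small $w_{j+1}$ and $\eps$, the set $\psi(B(x,\varrho))$ then has diameter less than $\kappa/10$ and lies within $\kappa/10$ of the unit sphere. In both cases $\psi(D)$ lies in a ball satisfying (i). Step 4 again applies, and $(c_{j+1})$ is proved.

\smallskip
\emph{Step 6: the new state.} Put $F'=F_N$ and
\[
R'(x)=\sup_y\big(2Wr_N(y)-d(x,y)/100\big).
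\]
This is $\frac1{100}$-Lipschitz and nonnegative, and $(c_N)$ gives $R'\leq R/W$. If $R'(x)>0$ and $y$ nearly attains the supremum, then $B(x,R'(x))\subset B(y,W_Nr_N(y))$. On this smaller ball we have $r_N\leq R'/(2W)\leq R'(x)/W$. Hence $(c_N)$ shows that $(F',R')$ is a state.

Assertion (2) is part of $(a_N)$. For (3), note that $r_N\leq2t/W$ on $B(x,t)$ when $t\geq R'(x)/2$. Use $(b_N)$ if $t\leq cR(x)$, and \eqref{E:large} with $j=N$ otherwise.
\end{proof}

\section{Proofs of the Main Results}\label{S:remains}

\begin{proof}[Proof of Theorem \ref{T:local}]
The implication $(b)\Rightarrow(a)$ follows by translating in the charts. Assume $(a)$, and fix a large $W$. Let $R_0$ be a sufficiently small positive constant, and let $F_0$ be a chart at $(a,R_0)$ for some $a\in U$, with $\eps$ small and $T$ large. Then $(F_0,R_0)$ is a state on a ball about $a$ whose radius is a large multiple of $R_0$. Iterating Proposition \ref{P:step} gives states $(F_k,R_k)$. Since $\sum_k\sup R_k\leq2R_0$, they are all defined on $B(a,R_0)$.

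Put $d_k(y)=\diam F_k(B(y,R_k(y)/8))$, with $d_k(y)=0$ if $R_k(y)=0$. The definition of a state and parts (1) and (2) of the proposition give
\[
|F_{k+1}(y)-F_k(y)|\leq\theta d_k(y),\qquad d_{k+1}(y)\leq\tfrac12d_k(y),
\]
where $\theta\to0$ as $W\to\infty$. Thus $F_k$ converges to a map $F$, and $|F-F_k|\leq2\theta d_k$.

Let $x,y,z\in B(a,R_0/20)$ satisfy $x\neq z$ and $d(x,y)\leq d(x,z)$. Put $t=4d(x,z)$, and choose $k$ with $R_{k+1}(x)/2\leq t\leq R_k(x)/2$. By part (3) of the proposition, $F_{k+1}$ is $\eta$-quasisymmetric on $B(x,t)$ above $Ct/W$. In particular,
\[
\Delta:=|F_{k+1}(x)-F_{k+1}(z)|>0,\qquad \diam F_{k+1}(B(x,t))\leq2\eta(4)\Delta.
\]
The balls defining $d_{k+1}$ at $x,y,z$ lie in $B(x,t)$. So at each of these points $|F-F_{k+1}|\leq4\theta\eta(4)\Delta\leq\Delta/4$, because $\eta$ is independent of $W$. We conclude that $F(x)\neq F(z)$ and
\[
|F(x)-F(y)|\leq H|F(x)-F(z)|,\qquad H=2\eta(1)+1.
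\]

The map $F$ is continuous. Otherwise there would be $\gamma>0$ and points $y_i$ with $d(x,y_{i+1})\leq d(x,y_i)/2$ and $|F(y_i)-F(x)|\geq\gamma$. The preceding inequality would make the points $F(y_i)$ both bounded and $\gamma/H$-separated, which is impossible in $\R^n$.

Hence $F$ is an embedding on a smaller closed ball, and it is quasisymmetric on the corresponding connected open ball by Fact \ref{F:QS}. The image of this open ball has dimension $n$, so it contains a Euclidean ball \cite[Theorem IV 3]{HuW}. The preimage of the Euclidean ball is open in $X$. This proves $(b)$ at one point, and homogeneity gives it at every point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}]
Diffeomorphisms of $M$ are quasisymmetric and act transitively on triples of distinct points. Hence $(c)\Rightarrow(b)\Rightarrow(a)$.

Assume $(a)$. The charts from Theorem \ref{T:local} have locally quasiconformal transition maps, so $X$ is a quasiconformal manifold. In dimensions other than four, homeomorphic quasiconformal manifolds without boundary admit a locally quasiconformal homeomorphism. This is Sullivan's theorem \cite{Sullivan}; see \cite[Section 4]{TV81}. Such a homeomorphism $X\to M$ is locally quasisymmetric by Fact \ref{F:QS}. Since $X$ is compact, it is quasisymmetric \cite[Theorem 2.23]{TV80}.
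\end{proof}

\begin{proof}[Proof of Corollary \ref{C:BL}]
Bi-Lipschitz maps are quasisymmetric, so the first assertion follows from Theorem \ref{T:local}. For the second, Theorem \ref{T:global} gives a quasisymmetric homeomorphism $f:\Sp^n\to X$. Put $\mu(E)=\mathcal H^n(f(E))$. By quasisymmetry and Ahlfors regularity, $\mu$ is doubling and
\[
\mu\big(B(p,|p-q|)\big)^{1/n}\quad\text{is comparable to}\quad d(f(p),f(q)).
\]
Thus $\mu$ is a metric doubling measure. Its density is a strong $A_\infty$ weight \cite{DS}, and $f$ is bi-Lipschitz for the associated metric on $\Sp^n$.
\end{proof}

\end{document}
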